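\documentclass[a4paper,10pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{definition}[prop]{Definition}
\newtheorem{Thm}{Theorem}
\newtheorem{Cor}{Corollary}
\renewcommand\qedsymbol{$\blacksquare$}
\newcommand\cA{\mathcal A}\newcommand\cB{\mathcal B}\newcommand\cC{\mathcal C}
\newcommand\cF{\mathcal F}\newcommand\cG{\mathcal G}\newcommand\cO{\mathcal O}
\newcommand\Lt{\otimes^{\mathbf L}}
\DeclareMathOperator\per{per}\DeclareMathOperator\thick{thick}
\DeclareMathOperator\add{add}\DeclareMathOperator\rad{rad}
\DeclareMathOperator\End{End}\DeclareMathOperator\Hom{Hom}
\DeclareMathOperator\Ext{Ext}\DeclareMathOperator\md{mod}

\title{On tilting modules, cluster categories and singularity categories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

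\begin{abstract}
Let $\Gamma$ be a homologically smooth dg algebra over an algebraically closed
field, without positive cohomology and with $H^0\Gamma$ finite dimensional. We
prove that the generalised cluster category of $\Gamma$ is the dg singularity
category of a finite dimensional algebra if and only if $NK_1(H^0\Gamma)=0$.
The algebra is built using one-point extensions, tilting modules and strong
shift equivalences. We deduce that every isolated toric singularity, every
isolated quotient singularity in characteristic zero and every complex rational
surface singularity has the singularity category of a finite dimensional
algebra. This includes all the simple singularities of even dimension. In
characteristic zero, the cluster category of a Jacobi-finite quiver with
potential has this property exactly when the potential is rigid.
\end{abstract}

\section*{Introduction}

We work over an algebraically closed field $k$. Tilting theory compares a finite
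dimensional algebra $A$ with the endomorphism algebras of its tilting modules.
In \cite{lemeur}, Le~Meur compares their Galois coverings by moving along the
Hasse diagram of tilting modules, and he ends by proposing to use the cluster
category instead of this diagram. Cluster categories have since been defined in
much greater generality \cite{amiot,kalck_yang}. Let $\Gamma$ be a dg algebra
such that:
\begin{center}
\hfill\textit{$\Gamma$ is homologically smooth, $H^i\Gamma=0$ for $i>0$, and
$\dim_kH^0\Gamma<\infty$.}\hfill$(H)$
\end{center}
Its \textbf{cluster category} is $\cC_\Gamma=\per\Gamma/D_{fd}(\Gamma)$, where
$D_{fd}(\Gamma)$ consists of the dg modules with finite dimensional total
cohomology. The categories $\cC_\Gamma$ include the cluster categories of
Jacobi-finite quivers with potential. They also include, up to direct summands,
the singularity categories $D_{sg}(R)=D^b(\md R)/\per R$ of all finite
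dimensional algebras and of many isolated singularities. This raises the
following problem:
\begin{center}
\hfill\textit{which cluster categories are singularity categories of finite
dimensional algebras?}\hfill$(P_1)$
\end{center}
Its geometric counterpart is:
\begin{center}
\hfill\textit{which singularities have the singularity category of a finite
dimensional algebra?}\hfill$(P_2)$
\end{center}

Positive answers are known for special families. For $(P_1)$, there are the
cluster categories attached to elements of Coxeter groups \cite{birs,art}. For
$(P_2)$, Kn\"orrer's periodicity \cite{knorrer} identifies the singularity
category of the Kleinian singularity of type $A_n$ with that of
$k[x]/(x^{n+1})$. Kalck and Karmazyn \cite{kalck_karmazyn} extended this to the
cyclic quotient surface singularities, and certain cone singularities are
treated in \cite{kalck,kalck_pavic}. Obstructions, in particular for Gorenstein
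algebras, are given in \cite{kps,kkp}.

Our main result answers $(P_1)$ completely. We compare dg categories up to Morita
equivalence. We write $NK_i(\Lambda)$ for the cokernel of
$K_i(\Lambda)\to K_i(\Lambda[t])$, and $A/^{\mathbf L}AeA$ for the derived
quotient of an algebra $A$ by an idempotent $e$.

\begin{Thm}\label{thm}
Let $\Gamma$ be a dg algebra satisfying $(H)$ and let $\Lambda=H^0\Gamma$. The
following conditions are equivalent:
\begin{enumerate}
\item $\cC_\Gamma$ is Morita equivalent to $D_{sg}(B)$ for some finite
dimensional algebra $B$.
\item $\Gamma$ is quasi-isomorphic to $A/^{\mathbf L}AeA$ for some finite
dimensional algebra $A$ of finite global dimension and some idempotent $e\in A$.
\item $NK_1(\Lambda)=0$.
\end{enumerate}
If $k$ has characteristic zero, they are also equivalent to:
\begin{enumerate}
\item[4.] $\rad\Lambda\subseteq[\Lambda,\Lambda]$.
\end{enumerate}
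\end{Thm}

Every finite dimensional algebra has the form $eAe$ with $A$ as in condition 2
(see \cite{auslander}). Hence the singularity categories of finite dimensional
algebras are exactly the categories $\cC_\Gamma$ with $NK_1(H^0\Gamma)=0$.

To treat $(P_2)$, let us call \textbf{resolution} of an algebra $R$ a pair
$(A,e)$ with the following properties: $A$ has finite global dimension and is
module-finite over a finitely generated central subalgebra, $eAe\simeq R$, and
$A/AeA$ is finite dimensional.

\begin{Cor}\label{cor1}
Assume that $R$ has a resolution. Then $D_{sg}(R)$ is Morita equivalent to the
singularity category of a finite dimensional algebra if and only if
$K_0(R)\to K_0(R[t])$ is bijective.
\end{Cor}

\begin{Cor}\label{cor2}
Let $\widehat R$ be the complete local ring of one of the following:
\begin{enumerate}
\item an isolated normal toric singularity,
\item an isolated quotient singularity, where $k$ has characteristic zero,
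\item a rational surface singularity, where $k=\mathbb C$.
\end{enumerate}
Then there is a triangle equivalence $D_{sg}(\widehat R)\simeq D_{sg}(B)$ with
$B$ a finite dimensional algebra. In characteristic zero, the same holds for the
simple singularities of even dimension, including those of types $D$ and $E$.
\end{Cor}

\begin{Cor}\label{cor3}
Assume that $k$ has characteristic zero. Let $(Q,W)$ be a finite quiver with
potential whose Jacobian ideal in $kQ$ is admissible. Its cluster category is
Morita equivalent to the singularity category of a finite dimensional algebra if
and only if $(Q,W)$ is rigid in the sense of \cite{dwz}.
\end{Cor}

That condition 2 forces conditions 3 and 4 goes back to the work of Lenzing
\cite{lenzing} and Igusa \cite{igusa} on algebras of finite global dimension. The
substance of Theorem~\ref{thm} is the construction of $A$ from condition 3. It
may be compared with \cite{nrs}, where every finitely presented algebra is
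obtained, up to Morita equivalence, as a universal localisation of a finite
dimensional algebra. Here we must divide out a projective module, and we must
recover the whole dg algebra.

Section~\ref{s1} collects the results we quote and computes the obstruction. In
Section~\ref{s2} we show that condition 2 is preserved when one kills a cycle or
inverts a rigid morphism. The second operation is carried out by a tilting
module. In Section~\ref{s3} we combine these operations with strong shift
equivalences in order to reach $H^0\Gamma$. Section~\ref{s4} deals with the
higher cohomology and proves Theorem~\ref{thm}. The corollaries are proved in
Section~\ref{s5}.

\section{Definitions and preliminary lemmata}\label{s1}

\textbf{Dg categories} (see \cite{keller,drinfeld}). Modules are right modules.
We denote by $\cA(a,b)$ the complex of morphisms from $a$ to $b$ in a dg category
$\cA$. We call $\cA$ \textbf{non-positive} if these complexes vanish in positive
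degrees, and \textbf{smooth} if $\cA$ is perfect as a bimodule. All quotients are
dg quotients. Following Drinfeld, the quotient by an object is obtained by freely
adjoining a contracting homotopy of this object.

Since $k$ is a field, freely adjoining generators with prescribed differentials
is a homotopy pushout. We shall use two instances of this.
\begin{enumerate}
\item[(a)] Let $x\in\cA(a,b)$ be a cycle of degree $-j$. To \textbf{kill} $x$ is
to form $\cA\langle y\rangle$ with $dy=x$. Up to Morita equivalence under
$\per\cA$, this is the pushout of the functor
$k[\bullet\to\bullet]\to\per\cA$ given by $x\colon a[j]\to b$ along the functor
$k[\bullet\to\bullet]\to k\sqcup k$ which sends the arrow to zero. So it depends
only on the isomorphism class of $x$ as a morphism of $H^0(\per\cA)$.
\item[(b)] Let $f$ be a cycle of degree $0$. We obtain $\cA[f^{-1}]$ by adjoining
the four components of a contracting homotopy of the cone of $f$. Their degrees
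are $0,-1,-1,-2$. This is the full subcategory on the objects of $\cA$ of the
quotient of $\per\cA$ by this cone. A dg functor sending $f$ to an identity
extends to $\cA[f^{-1}]$: send the generator of degree $0$ to the identity and
the others to zero.
\end{enumerate}
If $\cA'=\cA\langle V\rangle$ with $dV\subseteq\cA$, there is an exact sequence of
dg bimodules:
\begin{equation}\label{seq}
0\to\cA'\otimes V\otimes\cA'\xrightarrow{\ v\mapsto v\otimes1-1\otimes v\ }
\cA'\otimes_{\cA}\cA'\to\cA'\to0 .
\end{equation}
Its middle term computes the derived tensor product. In particular, adjoining
finitely many objects and generators preserves smoothness.
\medskip

\textbf{Derived quotients}. By definition, $A/^{\mathbf L}AeA$ is the dg
endomorphism algebra of $A$ in $\per A/\thick(eA)$. The next lemma is known, see
\cite{kalck_yang,tdv}.

\begin{lem}\label{lem_quot}
Let $(A,e)$ be a resolution of $R$ and let $\Gamma=A/^{\mathbf L}AeA$. Then
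$\Gamma$ satisfies $(H)$, $H^0\Gamma=A/AeA$, and $\cC_\Gamma$ is Morita equivalent
to $D_{sg}(R)$.
\end{lem}
\begin{proof}
By \cite{kalck_yang}, $\Gamma$ has no positive cohomology, $H^0\Gamma=A/AeA$ and
$\Gamma\Lt_A\Gamma\simeq\Gamma$. The simple modules over $A^{op}\otimes A$ are
tensor products of simple modules. So this noetherian algebra, which is finite
over its centre, has finite global dimension. Thus $A$ is smooth, and so is
$\Gamma\simeq\Gamma\Lt_AA\Lt_A\Gamma$.

Let $S$ be the sum of the simple $A/AeA$-modules and consider
$D^b(\md A)/\thick(eA\oplus S)$. Dividing first by $S$ gives $D^b(\md R)$, then
$D_{sg}(R)$. Dividing first by $eA$ gives, up to direct summands, $\per\Gamma$,
then $\cC_\Gamma$.
\end{proof}

\textbf{The obstruction}. For a dg category $\mathcal D$, let $NK_i(\mathcal D)$
be the cokernel of the split injection
$K_i(\mathcal D)\to K_i(\mathcal D\otimes k[t])$ in non-connective $K$-theory.
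These groups are Morita invariant, and dg quotients yield long exact sequences
\cite{schlichting}.

\begin{lem}\label{lem_K}
\begin{enumerate}
\item If $\Gamma$ satisfies $(H)$, then $NK_1(\cC_\Gamma)\simeq NK_1(H^0\Gamma)$.
\item If $R$ is a noetherian algebra, then $NK_1(D_{sg}(R))\simeq NK_0(R)$. This
group vanishes if $R$ is finite dimensional.
\item Let $\Lambda$ be finite dimensional and let $k$ have characteristic zero.
Then $NK_1(\Lambda)=0$ if and only if $\rad\Lambda\subseteq[\Lambda,\Lambda]$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $R$ be noetherian and let $N\in\md R[t]$. Write $N$ as an increasing union of
finitely generated $R$-submodules $F_n$ with $tF_n\subseteq F_{n+1}$. Then $N$ is
the colimit of the cokernels of the injective maps
$1\otimes t-t\otimes1\colon F_n\otimes k[t]\to F_{n+1}\otimes k[t]$. Being
finitely presented, $N$ is a direct summand of one of these cokernels.

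Now let $\mathcal D$ be $D^b(\md R)$, or $D_{fd}(\Gamma)$ with $R=H^0\Gamma$. By
the above, $\per(\mathcal D\otimes k[t])$ is the category of dg modules over
$R[t]$ (resp.\ $\Gamma[t]$) with finitely generated total cohomology. It has a
bounded $t$-structure with heart $\md R[t]$. The $K$-theory in degrees
$i\geqslant0$ of such a category is that of its heart \cite{barwick}, and
$K_i(\md R)\simeq K_i(\md R[t])$ by \cite{quillen}. Hence
$NK_0(\mathcal D)=NK_1(\mathcal D)=0$.

The long exact sequences now give $NK_1(D_{sg}(R))\simeq NK_0(R)$ and
$NK_1(\cC_\Gamma)\simeq NK_1(\Gamma)$. A dg algebra without positive cohomology
has the same $K_1$ as its $H^0$ \cite{waldhausen}, which proves 1. If $R$ is
finite dimensional, then $NK_0(R)=NK_0(R/\rad R)=0$, which proves 2.

For 3, write $\Lambda=S\oplus J$ with $S$ a semisimple subalgebra and
$J=\rad\Lambda$. In characteristic zero, the relative $K_1$ of a nilpotent ideal
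is the relative cyclic homology $HC_0$ \cite{goodwillie}. Therefore
$NK_1(\Lambda)\simeq(J/[\Lambda,J])\otimes tk[t]$. Finally,
$[\Lambda,\Lambda]=[S,S]\oplus[\Lambda,J]$.
\end{proof}

\textbf{Strong shift equivalence}. Let $y$ be an endomorphism of a finitely
generated projective $\Lambda$-module $F_0$. We say that $y$ is \textbf{strongly
shift equivalent to zero} if there are finitely generated projective modules
$F_1,\ldots,F_m$ and morphisms $a_s\colon F_{s-1}\to F_s$ and
$b_s\colon F_s\to F_{s-1}$ such that:
\begin{equation}\label{sse}
y=b_1a_1,\qquad a_sb_s=b_{s+1}a_{s+1}\quad(1\leqslant s<m),\qquad a_mb_m=0 .
\end{equation}
Boyle and Schmieding \cite{boyle_schmieding} proved that, over a ring with
$NK_1=0$, shift equivalent square matrices are strongly shift equivalent. A
nilpotent matrix is shift equivalent to zero. Moreover, one step as in
\eqref{sse} replaces $y$ by its extension by zero to a free module. So we have:

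\begin{lem}[\cite{boyle_schmieding}]\label{lem_sse}
If $NK_1(\Lambda)=0$, every nilpotent endomorphism of a finitely generated
projective $\Lambda$-module is strongly shift equivalent to zero.
\end{lem}

\section{Dg categories realised by algebras of finite global dimension}\label{s2}

In this section we extend condition 2 of Theorem~\ref{thm} to dg categories and
we exhibit three operations which preserve it.

\begin{definition}
Let $\cA$ be a dg category with finitely many objects. A \textbf{realisation} of
$\cA$ consists of:
\begin{enumerate}
\item[-] a finite dimensional algebra $A$ of finite global dimension,
\item[-] finitely generated projective $A$-modules $E$ and $P_a$ ($a\in\cA$)
whose direct sum is a generator,
\item[-] a quasi-equivalence $a\mapsto P_a$ between $\cA$ and the full
subcategory of $\per A/\thick E$ on the $P_a$.
\end{enumerate}
We call $\cA$ \textbf{realisable} if it has a realisation.
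\end{definition}

A dg algebra is realisable if and only if it satisfies condition 2: replace $A$
by the endomorphism algebra of the generator. By Lemma~\ref{lem_quot}, a
realisable $\cA$ is smooth, and $H^0\cA(a,b)$ is the quotient of
$\Hom_A(P_a,P_b)$ by the morphisms factoring through $\add E$. Since idempotents
lift, realisability depends only on the closure of the objects of $\cA$ under
direct sums and summands in $\per\cA$. It passes to $\cA^{op}$, by applying
$\Hom_A(-,A)$. It also passes to $\cA\sqcup k$.

\subsection{One-point extensions}

Let $M\in\md A$. The one-point extension $A[M]$ has finite global dimension. Its
indecomposable projective modules are those of $A$ and a new module $G$, with
$\rad G=M$ and $\End(G)=k$. For $X\in\per A$ we have:
\begin{equation}\label{orth}
\mathbf R\Hom(G,X)=0\qquad\text{and}\qquad\mathbf R\Hom(X,G/M)=0 .
\end{equation}
By the first equality, $\per A\to\per A[M]/\thick G$ is an equivalence. So
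$(A[M],E\oplus G,(P_a))$ is another realisation of $\cA$. We call it the
\textbf{enlargement by $M$} of the given one.

\begin{lem}\label{lem_free}
Let $\cA$ be realisable. Let $\cA'$ be obtained by adjoining an object $c$ and
free cycles $a_1\to c,\ldots,a_r\to c$ of degree $0$, where $a_i\in\cA$. Then
$\cA'$ is realisable.
\end{lem}
\begin{proof}
Let $M=\bigoplus P_{a_i}$. Use $A[M]$, the same module $E$, and $P_c=G$. The
category $\per A/\thick E$ is a full subcategory of $\per A[M]/\thick E$. By
\eqref{orth}, the morphisms starting at $G$ and those ending at $G/M$ are
unchanged in this quotient. So $G$ has endomorphism algebra $k$ and no morphism
to a shift of $P_a$, and $M\to G$ induces a bijection on morphisms from the shifts
of $P_a$. These are the morphisms of $\cA'$.
\end{proof}

\subsection{Killing a cycle}

\begin{prop}\label{prop_kill}
Let $\cA$ be realisable and let $x\in\cA(a,b)$ be a cycle of degree
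$-j\leqslant0$. The dg category obtained by killing $x$ is realisable.
\end{prop}
\begin{proof}
We first represent $x$ by a morphism of modules. Then we factor this morphism
through a new projective module, which we add to $E$.

$1)$ Represent $x$ by a diagram $P_a[j]\xleftarrow{s}X\to P_b$ of bounded
complexes of projective modules, where the cone of $s$ lies in $\thick E$. We may
take for $X$ the cocone of a morphism from $P_a[j]$ to a bounded complex in
$\add E$. Then the terms of $X$ of positive degree lie in $\add E$. They form a
subcomplex on which both morphisms vanish. Dividing by it, we may assume that $X$
lies in degrees $-r,\ldots,0$.

Now let $X$ be any complex of modules in degrees $-r,\ldots,0$ with $r>0$. Enlarge
the realisation by $X^{-r}$ and let $\iota\colon X^{-r}\to G$ be the inclusion.
Consider the complex:
\[
X'\colon\quad X^{-r}\xrightarrow{\binom d\iota}X^{-r+1}\oplus G
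\xrightarrow{(d\ \,0)}X^{-r+2}\to\cdots
\]
The projection $X'\to X$ is invertible in the quotient category. Since $\iota$ is
injective, $X'$ is quasi-isomorphic to a complex of modules in degrees
$-r+1,\ldots,0$. After $r$ such steps, $x$ is isomorphic in $\per A/\thick E$ to a
morphism of modules $w\colon W\to P_b$.

$2)$ Let $W^\bullet$ be a finite projective resolution of $W$. Let $\cB$ be the
dg category of the complexes $E$, $W^\bullet$ and $P_c$ ($c\in\cA$), so that
$\per\cB=\per A$. Let $\cB'$ be obtained from $\cB$ by freely adjoining:
\begin{enumerate}
\item[-] an object $N$,
\item[-] cycles $u\colon W^\bullet\to N$ and $v\colon N\to P_b$ of degree $0$,
\item[-] a morphism $h\colon W^\bullet\to P_b$ with $dh=w-vu$.
\end{enumerate}
On the objects of $\cB$, the category $\cB'$ is freely generated over $\cB$ by $h$
and $dh$. So $\cB\to\cB'$ is fully faithful on cohomology. A word of positive
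length with target $N$ ends with $u$, and one with source $N$ begins with $v$.
Hence, for $P$ among $E$ and the $P_c$:
\[
\cB'(P,N)\simeq\Hom_A(P,W),\quad\cB'(N,P)\simeq\Hom_A(P_b,P),\quad
\cB'(N,N)\simeq k\oplus\Hom_A(P_b,W).
\]
These complexes lie in degree $0$. Thus the dg endomorphism algebra of
$E\oplus N\oplus\bigoplus P_c$ is quasi-isomorphic to a finite dimensional algebra
$A'$, and $\per A'=\per\cB'$. Since $\cB$ is smooth, so is $\cB'$. Therefore $A'$
has finite global dimension.

$3)$ The quotient $\cB'/N$ is obtained by adjoining $\varepsilon$ with
$d\varepsilon=1_N$. On the objects of $\cB$, it is freely generated over $\cB$ by
the morphisms $z_n=v\varepsilon^nu$ ($n\geqslant0$) and $y=h+z_1$. We have
$dz_{2n+1}=z_{2n}$ and $dy=w$. The $z_n$ span an acyclic complex, so $\cB'/N$ is
Morita equivalent to the dg category obtained from $\cB$ by killing $w$. Dividing
by $E$ commutes with killing $w$, and $w$ is isomorphic to $x$ in the quotient. By
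(a) of Section~\ref{s1}, $(A',E\oplus N,(P_c))$ is the required realisation.
\end{proof}

\subsection{Inverting a rigid morphism}

\begin{prop}\label{prop_inv}
Let $\cA$ be realisable and let $f\in\cA(a,b)$ be a cycle of degree $0$ such that:
\[
H^0\cA(a,b)=f\circ H^0\cA(a,a)+H^0\cA(b,b)\circ f .
\]
Then $\cA[f^{-1}]$ is realisable.
\end{prop}
\begin{proof}
After an enlargement by $P_a$, we may assume that $P_a$ embeds in $E$. Then a left
$\add E$-approximation $g\colon P_a\to E_0$ is injective. Represent $f$ by a
morphism of modules and define $Z$ by the exact sequence:
\[
0\to P_a\xrightarrow{\ \delta=\binom fg\ }P_b\oplus E_0\to Z\to0 .
\]
Every morphism from $P_a$ to a module in $\add E$ factors through $g$. So
$\Ext^1_A(Z,E)=0$.

Let us prove that $\Ext^1_A(Z,Z)=0$. A morphism $P_a\to Z$ lifts to a morphism
$\binom\alpha\beta\colon P_a\to P_b\oplus E_0$. By hypothesis,
$\alpha=fs+tf+\gamma g$ for some $s,t,\gamma$. Also $\beta-gs=\gamma'g$ for some
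$\gamma'$. Hence:
\[
\binom\alpha\beta=\delta s+\begin{pmatrix}t&\gamma\\0&\gamma'\end{pmatrix}\delta .
\]
So the morphism $P_a\to Z$ factors through $\delta$, as required.

Thus $U=Z\oplus E$ has projective dimension at most one and no self-extension.
For $c\in\cA$, choose a universal extension $0\to P_c\to X_c\to U^{m_c}\to0$. By
Bongartz's lemma \cite{bongartz}, $T=U\oplus\bigoplus X_c$ is a tilting module. So
$A'=\End_A(T)$ has finite global dimension, and the equivalence
$\per A\simeq\per A'$ turns $U$ and the $X_c$ into projective modules. In
$\per A/\thick E$, the module $Z$ is the cone of $f$. In $\per A/\thick U$ we have
$X_c\simeq P_c$. Therefore $(A',U,(X_c))$ realises $\cA[f^{-1}]$.
\end{proof}

\section{Construction of the projective modules over $H^0\Gamma$}\label{s3}

Our next aim is to produce a realisable dg category whose $H^0$ maps onto that of
$\Gamma$. We describe an elementary operation on categories of projective
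modules, we show that it suffices when $NK_1$ vanishes, and we lift it to
realisable dg categories.

Let $\Lambda$ be a finite dimensional algebra. A \textbf{configuration} $Y$ over
$\Lambda$ consists of a finite family $(L_a)$ of finitely generated projective
modules, possibly with repetitions, and of subspaces
$Y(a,b)\subseteq\Hom_\Lambda(L_a,L_b)$. We require that $1\in Y(a,a)$ and that
these subspaces be stable under composition. We call $Y$ \textbf{full} if all the
inclusions are equalities. We allow two moves.
\begin{enumerate}
\item[$(M_1)$] Add an object $a$, with any $L_a$, with $Y(a,a)=k\cdot1$ and with no
non-zero morphism to or from the other objects.
\item[$(M_2)$] Replace $Y$ by the configuration generated by $Y$ and a morphism
$\varphi\colon L_a\to L_b$, provided that:
\[
\varphi\circ Y(b,a)\subseteq Y(b,b)\qquad\text{or}\qquad
Y(b,a)\circ\varphi\subseteq Y(a,a).
\]
\end{enumerate}
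In other words, a morphism may be added if it creates no new endomorphism at one
of its two ends. A configuration is \textbf{constructible} if it is obtained from
the empty one by finitely many moves.

\begin{prop}\label{prop_conf}
Assume that every radical endomorphism of a finitely generated projective
$\Lambda$-module is strongly shift equivalent to zero. Then there is a full
constructible configuration containing all the indecomposable projective modules.
\end{prop}
\begin{proof}
We start with an observation. If $Y(a,a)=\End_\Lambda(L_a)$, then $(M_2)$ allows
us to add any morphism starting or ending at $a$. Suppose that every
indecomposable projective module occurs as such an $L_a$. Every morphism between
projective modules is a sum of morphisms factoring through these. So $Y$ can be
made full by finitely many moves. This proves the proposition when $\Lambda$ is
semisimple.

We proceed by induction on the Loewy length. Let $I$ be the last non-zero power of
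$\rad\Lambda$, so that $I^2=0$. Projective modules and radical endomorphisms lift
from $\Lambda/I$ to $\Lambda$, so $\Lambda/I$ inherits the hypothesis. Choose a
sequence of moves over $\Lambda/I$ giving a configuration as in the statement. We
may assume that the moves $(M_1)$ come first. Lift its modules to projective
$\Lambda$-modules $L_1,\ldots,L_n$ and introduce these by $(M_1)$. We call them the
\emph{main} objects. Let $I(i,j)$ be the space of the morphisms $L_i\to L_j$ which
vanish modulo $I$.

$1)$ \emph{We may obtain $Y(i,i)=k+I(i,i)$ for every $i$, with no morphism between
distinct main objects.} Assume that $Y(i,i)\subseteq k+I(i,i)$ and let
$y\in I(i,i)$. Choose a chain \eqref{sse} with $F_0=L_i$. After inserting one step,
we may assume that $F_1=L_i$, $a_1=1$ and $b_1=y$. Add $F_1,\ldots,F_m$ as new
objects by $(M_1)$. Then add the morphisms in the order:
\[
a_m,\ b_m,\ a_{m-1},\ b_{m-1},\ \ldots,\ a_1,\ b_1 .
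\]
Adding $a_s$ is allowed because $Y(F_s,F_{s-1})=0$ at that time. When we come to
$b_s$, we have:
\[
Y(F_{s-1},F_s)\circ b_s=Y(F_s,F_s)\circ a_s\circ Y(F_{s-1},F_{s-1})\circ b_s .
\]
If $s>1$, then $Y(F_{s-1},F_{s-1})=k$. If $s=1$, then
$Y(F_0,F_0)\circ b_1=k\,b_1$ because $I^2=0$. In both cases the right hand side
is $Y(F_s,F_s)\circ a_sb_s$. By \eqref{sse}, $a_sb_s$ already lies in
$Y(F_s,F_s)$. So adding $b_s$ is allowed.

At the end, $Y(i,i)$ contains $y=b_1a_1$. Every new endomorphism of $i$ factors
through $b_1$, so we still have $Y(i,i)\subseteq k+I(i,i)$. We repeat this for a
basis of each $I(i,i)$, using new objects each time.

$2)$ \emph{We may obtain in addition $Y(i,j)=I(i,j)$ for $i\neq j$.} Indeed, for
$\varphi\in I(i,j)$ we have $\varphi\circ Y(j,i)\subseteq I(j,j)\subseteq Y(j,j)$.

$3)$ On the main objects, $Y$ is now the inverse image of the configuration over
$\Lambda/I$ obtained after the moves $(M_1)$. Perform the remaining moves of the
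chosen sequence, lifting each morphism arbitrarily. At each step, the restriction
of $Y$ to the main objects is the inverse image of the corresponding configuration
over $\Lambda/I$. So the condition of $(M_2)$ holds because it holds modulo $I$.

In the end, $Y$ is full on the main objects. These include all the indecomposable
projective modules, so the initial observation applies.
\end{proof}

Now let $\Gamma$ satisfy $(H)$ and let $\Lambda=H^0\Gamma$. Let $\cF$ be the
truncation $\tau_{\leqslant0}$ of the full dg subcategory $\add\Gamma$ of
$\per\Gamma$. It is non-positive and quasi-equivalent to $\add\Gamma$, and
$H^0\cF$ is the category of finitely generated projective $\Lambda$-modules. A
\textbf{model} is a non-positive realisable dg category $\cA$ together with a dg
functor $\pi\colon\cA\to\cF$. Its \textbf{image} is the configuration formed by the
modules $H^0\pi(a)$ and the images of the spaces $H^0\cA(a,b)$.

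Notice that a cycle $x$ of a model can be killed whenever $\pi(x)$ is a boundary.
Indeed, $\pi$ extends to $\cA\langle y\rangle$, which is again a model by
Proposition~\ref{prop_kill}. The image does not change.

\begin{prop}\label{prop_model}
Every constructible configuration over $\Lambda$ is the image of a model.
\end{prop}
\begin{proof}
The move $(M_1)$ is obtained by passing to $\cA\sqcup k$. Let $(\cA,\pi)$ be a
model with image $Y$ and let $\varphi$ be as in $(M_2)$. The two conditions of
$(M_2)$ are exchanged by passing to opposite categories. So we may assume that
$\varphi\circ Y(b,a)\subseteq Y(b,b)$.

Adjoin an object $c$ and free cycles $f\colon b\to c$ and $p\colon a\to c$. Set
$\pi(c)=\pi(b)$ and $\pi(f)=1$, and let $\pi(p)$ represent $\varphi$. This is a
model by Lemma~\ref{lem_free}. The image of its morphisms from $b$ to $c$ is:
\[
Y(b,b)+\varphi\circ Y(b,a)=Y(b,b).
\]
Kill finitely many cycles $b\to c$ of degree $0$, so as to make $H^0\pi$ injective
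on the morphisms from $b$ to $c$. In the resulting model $\cA'$ we have
$H^0\cA'(b,c)=f\circ H^0\cA'(b,b)$. So $\cA'[f^{-1}]$ is realisable by
Proposition~\ref{prop_inv}. It is non-positive, and $\pi$ extends to it by (b) of
Section~\ref{s1}.

The object $c$ is now isomorphic to $b$ in $H^0$, so we may remove it. The degree
$0$ part of $\cA'[f^{-1}]$ is generated by that of $\cA$, by $p$, by $f$ and by
the homotopy inverse of $f$. Hence the new image is generated by $Y$ and
$\varphi$.
\end{proof}

\section{Realisation of $\Gamma$ and proof of the main theorem}\label{s4}

It remains to correct the cohomology in negative degrees. The following lemma
shows that finitely many steps suffice. It is an associative form of a standard
argument on the cotangent complex, compare \cite[\S7.4.3]{lurie}.

\begin{lem}\label{lem_cells}
Let $\pi\colon\cA\to\cG$ be a dg functor between smooth non-positive dg
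categories, which is the identity on a finite set of objects and induces an
isomorphism on $H^0$. Assume that $H^0\cG$ is a basic finite dimensional algebra
whose primitive idempotents are given by the objects. Then $\pi$ extends to a
quasi-isomorphism after successively killing finitely many cycles.
\end{lem}
\begin{proof}
Write $\Lambda=H^0\cG$ and $S=\Lambda/\rad\Lambda$. Let $C$ be the cone of $\pi$.
It has no cohomology in degrees $\geqslant0$. Let $\Omega$ be the fibre of the
multiplication $\cG\Lt_\cA\cG\to\cG$. It is a perfect $\cG$-bimodule because $\cA$
and $\cG$ are smooth. So the following number is finite:
\[
\ell(\pi)=\dim_kH^*(S\Lt_\cG\Omega\Lt_\cG S).
\]
The map $\gamma\mapsto\gamma\otimes1-1\otimes\gamma$ induces a morphism of
$\cA$-bimodules $C\to\Omega$, and an isomorphism $\cG\Lt_\cA C\simeq\Omega$ of
one-sided modules.

Assume that $C$ is not acyclic and let $-m\leqslant-1$ be the top degree of its
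cohomology. Then $-m$ is also the top degree for $\Omega$, and
$H^{-m}C\simeq H^{-m}\Omega$ as $\Lambda$-bimodules. This bimodule is finitely
generated because $\Omega$ is perfect. Its projective cover is a finite sum of
bimodules $\Lambda e_b\otimes e_a\Lambda$. The generator of each summand is
represented in $C$ by a pair $(x,\gamma)$, where $x\in\cA(a,b)$ is a cycle of
degree $1-m$ and $d\gamma=\pi(x)$.

For each of these pairs adjoin $y$ with $dy=x$, and set $\pi'(y)=\gamma$. This
gives $\pi'\colon\cA\langle V\rangle\to\cG$. It satisfies the same hypotheses,
since for $m=1$ the cycles $x$ were already boundaries. By \eqref{seq}, the new
bimodule $\Omega'$ is the cone of the morphism $\cG\otimes V\otimes\cG\to\Omega$
defined by the chosen generators. As we started from a projective cover, this
morphism induces an isomorphism from $V$ onto
$H^{-m}(S\Lt_\cG\Omega\Lt_\cG S)$. So $\ell(\pi')=\ell(\pi)-\dim V<\ell(\pi)$, and
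the process stops.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm}]
Condition 2 implies condition 1 by Lemma~\ref{lem_quot}, with $B=eAe$. By
Lemma~\ref{lem_K}, condition 1 implies condition 3, and conditions 3 and 4 are
equivalent in characteristic zero.

Assume condition 3. By Lemma~\ref{lem_sse} and Propositions~\ref{prop_conf} and
\ref{prop_model}, there is a model $(\cA,\pi)$ whose image is full and contains
all the indecomposable projective $\Lambda$-modules. After killing finitely many
cycles of degree $0$, we may assume that $H^0\pi$ is fully faithful.

Choose one object of $\cA$ for each indecomposable projective module. Every other
object is a direct sum of these in $H^0(\per\cA)$, so we may remove the others.
Let $\cG$ be the full subcategory of $\cF$ on the images of the remaining objects.
It is Morita equivalent to $\Gamma$, hence smooth. By Lemma~\ref{lem_cells} and
Proposition~\ref{prop_kill}, $\cG$ is realisable. The closure of its objects under
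direct sums and summands is $\add\Gamma$. Therefore $\Gamma$ is realisable, which
is condition 2.
\end{proof}

\section{On singularities and quivers with potential}\label{s5}

\begin{proof}[Proof of Corollary~\ref{cor1}]
Let $(A,e)$ be a resolution of $R$ and let $\Gamma=A/^{\mathbf L}AeA$. By
Lemmata~\ref{lem_quot} and \ref{lem_K}, $D_{sg}(R)$ is Morita equivalent to
$\cC_\Gamma$ and $NK_0(R)\simeq NK_1(H^0\Gamma)$. So Theorem~\ref{thm} applies.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor2}]
In each case, $\widehat R$ is the completion of a finitely generated algebra $R$
at its only singular point. Then $D_{sg}(\widehat R)$ is the idempotent completion
of $D_{sg}(R)$ (see \cite{orlov}). The singularity category of a finite
dimensional algebra is idempotent complete \cite{chen}. So it suffices to give a
resolution $(A,e)$ of $R$, and to check either that $NK_0(R)=0$ or, in
characteristic zero, that $\Lambda=A/AeA$ satisfies
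$\rad\Lambda\subseteq[\Lambda,\Lambda]$.

$1)$ Let $R$ be the algebra of a normal affine monoid. By \cite{fms}, there is a
finite direct sum $M$ of reflexive modules of rank one such that
$A=\End_R(R\oplus M)$ has finite global dimension. Let $e$ be the projection onto
$R$. Since $M$ is locally free on the regular locus, $A/AeA$ is finite
dimensional. By \cite{gubeladze}, the finitely generated projective modules over
the algebra of a normal affine monoid are free. This applies to $R[t]$, so
$NK_0(R)=0$.

$2)$ We may write $R=S^G$ with $S=k[V]$, where the finite group
$G\subseteq GL(V)$ acts freely on $V\setminus\{0\}$. Let $A=S*G$ be the skew group
algebra and let $e=\frac1{|G|}\sum_gg$. Then $A$ has finite global dimension and
$eAe\simeq R$. By freeness, $A/AeA$ is supported at the origin. Its radical is the
image of $S_+*G$, where $S_+$ is the ideal of the origin.

Let $g\neq1$. For $x\in V^*$ and $s\in S$ we have $[x,sg]=(x-g(x))sg$. As $1-g$ is
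invertible on $V^*$, we get $S_+g\subseteq[A,A]$. Next, let $s\in S_+$. Modulo
$[A,A]$, it is congruent to each $gsg^{-1}$, hence to its average
$r\in S_+^G$. By the previous case, $r$ is congruent to $|G|\,re$, which lies in
$AeA$. Thus $\rad\Lambda\subseteq[\Lambda,\Lambda]$.

$3)$ Let $f\colon X\to\operatorname{Spec}R$ be the minimal resolution. Its reduced
exceptional divisor $C$ has normal crossings and consists of smooth rational
curves $C_1,\ldots,C_r$. By \cite[\S3]{vdb}, $X$ has a tilting bundle
$\cO_X\oplus\mathcal M$. Its endomorphism algebra $A$, with the projection $e$ onto
$\cO_X$, is a resolution of $R$. Moreover, $\Lambda=A/AeA$ has $r$ simple modules,
which correspond to the sheaves $\cO_{C_i}(-1)$.

Derived invariance of Hochschild homology and the Hochschild--Kostant--Rosenberg
decomposition give $A/[A,A]\simeq H^0(X,\cO_X)\oplus H^1(X,\Omega^1_X)$. The
subalgebra $eAe$ projects isomorphically onto the first summand. Hence:
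\[
\dim\Lambda/[\Lambda,\Lambda]=\dim H^1(X,\Omega^1_X)
\leqslant r+\dim H^1(X,\Omega^1_X(\log C)(-C)),
\]
because $\Omega^1_X(\log C)(-C)$ is the kernel of the surjection
$\Omega^1_X\to\bigoplus\Omega^1_{C_i}$.

The last cohomology group vanishes (see \cite{steenbrink}), for the following
reason. Analytically, $\Omega^\bullet_X(\log C)(-C)$ resolves the extension by zero
of the constant sheaf on $X\setminus C$. So its derived direct image vanishes at
the singular point. Since $R^1f_*\Omega^2_X=0$, the associated spectral sequence
shows that $R^1f_*\cO_X(-C)\to R^1f_*\Omega^1_X(\log C)(-C)$ is surjective. Its
source is zero because $R^1f_*\cO_X=0$ and $H^0(C,\cO_C)=\mathbb C$.

So $\dim\Lambda/[\Lambda,\Lambda]\leqslant r$. On the other hand,
$\Lambda/([\Lambda,\Lambda]+\rad\Lambda)$ has dimension $r$. Therefore
$\rad\Lambda\subseteq[\Lambda,\Lambda]$.

Finally, a simple singularity of positive even dimension has the singularity
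category of a Kleinian singularity \cite{knorrer}, to which $2)$ applies.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor3}]
The cluster category is $\cC_\Gamma$, where $\Gamma$ is the Ginzburg dg algebra
\cite{amiot}. This dg algebra is non-positive and smooth \cite{keller_cy}, and
$\Lambda=H^0\Gamma$ is the Jacobian algebra. The radical of $\Lambda$ is spanned by
the paths of positive length, and a path which is not a cycle is a commutator. So
$\rad\Lambda\subseteq[\Lambda,\Lambda]$ if and only if every cycle is cyclically
equivalent to an element of the Jacobian ideal. This is rigidity.
\end{proof}

\section*{Final remark}
Theorem~\ref{thm} decides whether $B$ exists, but it gives little control on $B$.
In particular, we do not prove that $B$ can be chosen Gorenstein when $\Gamma$ is
Calabi--Yau, even for the Kleinian singularities of types $D$ and $E$. Nor do we
address the questions of \cite{lemeur} on Galois coverings. A natural next problem
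is to decide which Galois coverings of $H^0\Gamma$ come from Galois coverings of a
suitable algebra $A$. Our construction does not settle it, because the chains
\eqref{sse} need not be homogeneous for a given group grading.

\end{document}
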